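# The Σ¹-conjecture for Artin groups is false, and their BNS invariants are not computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Σ¹-conjecture predicts the Bieri–Neumann–Strebel invariant of an Artin group from its defining graph. We disprove it with a group on four generators. We then show that no computable criterion can replace it. Even for triangle-free graphs, it is undecidable whether a given character has finitely generated kernel, and whether the commutator subgroup is finitely generated. In the other direction, we prove the conjecture for every Artin group with no edge labelled 4, and we determine exactly the sets of labels for which it always holds.

## 1. Introduction

### 1.1. The problem and previous results

Let $\Gamma$ be a finite simplicial graph with vertex set $S$ and edges labelled by integers $\ge2$. The Artin group $A_\Gamma$ is generated by $S$. Each edge $st$ with label $\ell$ gives a relation $sts\cdots=tst\cdots$, with $\ell$ letters on each side.

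Let $\chi:G\to\mathbb R$ be a nonzero character of a finitely generated group. Its ray $[\chi]$ belongs to the Bieri–Neumann–Strebel invariant $\Sigma^1(G)$ if the elements with $\chi\ge0$ span a connected subgraph of the Cayley graph [BNS].

For $G=A_\Gamma$, an edge $st$ is *dead* if its label is even and at least 4, and $\chi(s)+\chi(t)=0$. The *living subgraph* $\mathrm{Liv}(\chi)$ is obtained from $\Gamma$ by deleting the dead edges and the vertices with $\chi(s)=0$. It is *dominant* if every vertex outside it has a neighbour in it.

**Σ¹-conjecture** (Almeida–Kochloukova [AK1]; see also [A2]). *$[\chi]\in\Sigma^1(A_\Gamma)$ if and only if $\mathrm{Liv}(\chi)$ is connected and dominant.*

The problem goes back to Meier [M] and Meier–Meinert–VanWyk [MMV], who proved the "if" direction. The converse was known in the following main cases:

- right-angled Artin groups [MV] and trees [MMV];
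- graphs of circuit rank one or two [AK1, A2], and some families of higher circuit rank [AK2, A1];
- even Artin groups in which every closed reduced path with labels $>2$ has odd length [K];
- graphs for which a single prime divides $\ell/2$ for all even labels $\ell>2$ [EM];
- "balanced" graphs [E], which include those of [K] and those of coherent Artin groups.

Kochloukova [K] gave examples in which the metabelian quotient does not detect the predicted obstruction. Escartín-Ferrer [E] records as open the question of when a two-dimensional Artin group has finitely generated commutator subgroup. For arbitrary finitely presented groups, $\Sigma^1$ is known not to be computable [CDKV].

### 1.2. New results

**Theorem A.** *Let $n\ge3$ be odd and let $\Gamma$ be the complete graph on $u_1,u_2,v_1,v_2$. Label $u_1v_1$, $u_1v_2$ and $u_2v_1$ by $4$, label $u_2v_2$ by $2n$, and label $u_1u_2$ and $v_1v_2$ arbitrarily. Put $\chi(u_i)=-1$ and $\chi(v_i)=1$. Then $\mathrm{Liv}(\chi)$ is disconnected, but $[\chi]\in\Sigma^1(A_\Gamma)$. Hence the Σ¹-conjecture is false.*

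By the results on circuit rank at most two, no connected graph with fewer edges gives a counterexample.

**Theorem B.** *Neither of the following problems can be solved by an algorithm.*

*(a) Given a triangle-free graph $\Gamma$ with labels in $\{2,4,6,8\}$, and a character with $\chi(S)=\{\pm1\}$, decide whether $[\chi]\in\Sigma^1(A_\Gamma)$, or equivalently whether $\ker\chi$ is finitely generated.*

*(b) Given a triangle-free graph $\Gamma$ with labels in $\{2,3,4,6,8,12\}$, decide whether $[A_\Gamma,A_\Gamma]$ is finitely generated.*

Artin groups of triangle-free graphs are two-dimensional and of FC type. So the question recorded in [E] has no algorithmic answer.

**Theorem C.** *Suppose that the vertices with $\chi\ne0$ can be divided into two nonempty sets such that every edge between them is dead and has label at least $6$. Then $[\chi]\notin\Sigma^1(A_\Gamma)$. In particular, the Σ¹-conjecture holds for every Artin group with no label equal to $4$.*

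**Corollary D.** *Let $\Lambda\subseteq\{2,3,\dots\}$. The Σ¹-conjecture fails for some graph with labels in $\Lambda$ if and only if $\Lambda$ contains both $4$ and one of $6,10,14,\dots$.*

### 1.3. Method

The starting point is Farber's work on closed 1-forms [F]. There, a cohomology class twisted by a number that is not a Dirichlet unit obstructs fibring [F, Corollary 1.3]. To control such classes, Farber cuts along a level set and obtains a complex depending on a parameter $\tau$. Its value at $\tau=0$ sees one slab relative to one of its ends. Surjectivity at $\tau=0$ forces surjectivity for generic $\tau$ [F, Lemma 5].

For a dead edge $uv$ with label $2m$, the corresponding twisted cocycle equation is
$$N_m(vu)(\tau v-1)x=0,\qquad\text{where } N_m(g)=1+g+\dots+g^{m-1}.$$
Theorem C comes from solving these equations for all $\tau$, in a representation of higher rank. In Theorem A, the four coefficients $N_m(vu)$ at $\tau=0$ generate the unit left ideal. This is the counterpart of the condition $p(0)=1$ in Farber's lemma. To prove Theorems A and B we use a permutation version of the equation at $\tau=0$, which we call a *fork*.

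Rank-one twisted modules were applied to the conjecture in [K]. General bounds on $\Sigma^1$ from higher-rank coefficients appear in [LS].

### 1.4. Quoted facts

**(F1)** [BNS] Let $G$ be finitely generated. A subgroup $H\supseteq[G,G]$ is finitely generated if and only if $[\chi]\in\Sigma^1(G)$ for all $\chi\neq0$ vanishing on $H$.

The map $\theta:s\mapsto s^{-1}$ defines an automorphism of $A_\Gamma$, so $\Sigma^1(A_\Gamma)=-\Sigma^1(A_\Gamma)$. Thus, for integer-valued $\chi$, we have $[\chi]\in\Sigma^1(A_\Gamma)$ if and only if $\ker\chi$ is finitely generated.

**(F2)** [M, MMV] If $\mathrm{Liv}(\chi)$ is connected and dominant, then $[\chi]\in\Sigma^1(A_\Gamma)$. If it is not dominant, then $[\chi]\notin\Sigma^1(A_\Gamma)$.

**(F3)** [vdL] The Artin group of an induced subgraph of $\Gamma$ embeds naturally in $A_\Gamma$.

**(F4)** [Mi] $F_2\times F_2$ has a finitely generated subgroup with undecidable membership problem.

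## 2. Forks and the counterexample

Call $\Gamma$ *two-sided* if $S$ is divided into nonempty *sides* $U$ and $V$, and every edge between the sides has even label at least 4. In Sections 2 and 4, $\chi$ is the character equal to $-1$ on $U$ and $1$ on $V$. Put $\bar s=s$ for $s\in U$ and $\bar s=s^{-1}$ for $s\in V$, so that $\chi(\bar s)=-1$.

A *graded action* is a left action on a set $X=\bigsqcup_{k\in\mathbb Z}X_k$ such that $gX_k=X_{k+\chi(g)}$. Points of $X_k$ have *height* $k$.

**Definition.** A *fork* is a graded action of $A_\Gamma$ together with points $\xi_k,\eta_k\in X_k$, for $k\in\mathbb Z$, such that
$$u\xi_k=\xi_{k-1}\ \ (u\in U),\qquad v\eta_{k-1}=\eta_k\ \ (v\in V),\qquad \xi_k=\eta_k\ \ (k<0).$$
It is *proper* if $\xi_0\ne\eta_0$.

In every fork, $vu\,\xi_0=\eta_0$ for all $u\in U$ and $v\in V$. The next lemma adapts standard descriptions of $\Sigma^1$ (compare [BNS, B]).

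**Lemma 2.1.** *If there is a proper fork, then $\ker\chi$ is not finitely generated. The converse holds if each side spans a connected subgraph.*

*Proof.* Put $H=\ker\chi$. In a fork, each element of $H$ fixes $\xi_k$ for all sufficiently negative $k$. If $H$ is finitely generated, it therefore fixes some $\xi_k$. Being normal, it fixes the whole orbit of $\xi_k$, which contains $\xi_0$. Hence $\eta_0=vu\xi_0=\xi_0$.

Conversely, suppose that both sides are connected and no fork is proper. Fix $t\in U$. The group $H$ is generated by the elements
$$x_{s,k}=t^{k-1}\,\bar s\,t^{-k}\qquad(s\in S,\ k\in\mathbb Z).$$
For $I\subseteq\mathbb Z$, let $H_I$ be generated by those with $k\in I$. Put $H_-=H_{(-\infty,-1]}$. Grade $X=A_\Gamma/H_-$ by $\chi$, and let $\zeta_k=t^{-k}H_-$. Then $\bar s\zeta_k=\zeta_{k-1}$ if and only if $x_{s,k}\in H_-$. Consequently the points $\zeta^s_k=\bar s^{\,-k-1}\zeta_{-1}$ satisfy $\zeta^s_k=\zeta_k$ for $k<0$.

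Suppose that $s,s'$ lie on the same side and are joined by an edge with label $\ell$. We show by induction on $k\ge0$ that $\zeta_k^s=\zeta_k^{s'}$. The relation has the form $W\bar s'=W'\bar s$, where $W,W'$ are positive words of length $\ell-1$ in $\bar s,\bar s'$. By induction, both $W$ and $W'$ send $\zeta^s_{k-1}$ to $\zeta^s_{k-\ell}$. Thus
$$W\bar s'\zeta_k^s=W'\zeta^s_{k-1}=W\zeta^{s'}_{k-1}.$$
Cancelling $W$ gives $\zeta_k^s=\zeta_k^{s'}$.

By connectedness, $\xi_k=\zeta_k^u$ and $\eta_k=\zeta_k^v$ do not depend on $u\in U$ and $v\in V$. They form a fork. It is not proper, so $\zeta_0^s=\zeta_0^t=\zeta_0$ for all $s$. This says that every $x_{s,0}$ lies in $H_-$, and hence in $H_{[-r,-1]}$ for some $r$.

Conjugating by powers of $t$ gives $H_{\{k\}}\subseteq H_{[k-r,k-1]}$ for all $k$. Since $\theta(x_{s,k})=x_{s,1-k}^{-1}$, we also have $H_{\{k\}}\subseteq H_{[k+1,k+r]}$ for all $k$. Therefore $H=H_{[1,r]}$. ∎

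**Lemma 2.2.** *If $u\in U$ and $v\in V$ are joined by an edge with label $2m$, then $(vu)^m\xi_0=\xi_0$ in every fork.*

*Proof.* The element $(vu)^m$ fixes $\xi_{-1}$. It commutes with $u$, because $u(vu)^m=(uv)^mu=(vu)^mu$. So it fixes $u^{-1}\xi_{-1}=\xi_0$. ∎

In a fork, define points of $X_{-1}$ by
$$\alpha(u)=u\eta_0\quad(u\in U),\qquad \alpha(v)=v^{-1}\xi_0\quad(v\in V).$$
For any $u\in U$ and $v\in V$ we have $(vu)^2\xi_0=v\alpha(u)$. Hence
$$(vu)^2\xi_0=\xi_0\iff\alpha(u)=\alpha(v).\tag{1}$$

**Proof of Theorem A.** The four edges $u_iv_j$ are dead, so $\mathrm{Liv}(\chi)$ has two components. In any fork, Lemma 2.2 and (1) give
$$\alpha(u_2)=\alpha(v_1)=\alpha(u_1)=\alpha(v_2).$$
So $(v_2u_2)^2$ fixes $\xi_0$. By Lemma 2.2, so does $(v_2u_2)^n$. Since $n$ is odd, $\xi_0=v_2u_2\xi_0=\eta_0$. Thus no fork is proper. By Lemma 2.1, $\ker\chi$ is finitely generated, and so $[\chi]\in\Sigma^1(A_\Gamma)$. ∎

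## 3. Twisted cocycles and the proof of Theorem C

**Lemma 3.1.** *Let $\chi$ be a real character that is nonzero on every vertex. Let $S=U\sqcup V$ with $U,V$ nonempty, and suppose that every edge between $U$ and $V$ is dead. Suppose there are a complex representation $\rho:A_\Gamma\to GL(E)$ and a vector $x\ne0$ such that*
$$N_m(\rho(uv))x=N_m(\rho(vu))x=0$$
*whenever $u\in U$ and $v\in V$ are joined by an edge with label $2m$. Then $[\chi]\notin\Sigma^1(A_\Gamma)$.*

*Proof.* Let $A_\Gamma$ act on $M=\bigoplus_{r\in\mathbb R}E\tau^r$ by $g(e\tau^r)=\rho(g)e\,\tau^{r+\chi(g)}$, and identify $x$ with $x\tau^0$. Define $\delta$ on the free group on $S$ by
$$\delta(gh)=\delta(g)+g\delta(h),\qquad\delta(u)=0\ \ (u\in U),\qquad\delta(v)=(v-1)x\ \ (v\in V).$$
It respects the relations within $U$, where it vanishes. It respects those within $V$, where it equals $g\mapsto(g-1)x$. For an edge $uv$ with label $2m$ we have $\chi(uv)=0$, so
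$$\delta((uv)^m)-\delta((vu)^m)=(u-1)N_m(vu)(v-1)x=(u-1)\big(vN_m(uv)-N_m(vu)\big)x=0.$$
Thus $\delta$ is defined on $A_\Gamma$.

For $s\in S$, the difference $\delta(gs)-\delta(g)$ involves only the powers $\tau^{\chi(g)}$ and $\tau^{\chi(gs)}$. So if $[\chi]\in\Sigma^1(A_\Gamma)$, then $\delta(g)$ involves no negative power of $\tau$ for any $g\in\ker\chi$.

Now choose any $u\in U$ and $v\in V$, and put $g=(vu)^{-1}uv\in\ker\chi$. Then
$$\delta(g)=(vu)^{-1}(u-1)(v-1)x.$$
This is nonzero, because $s-1$ is injective on $M$ when $\chi(s)\neq0$. Hence $\delta(u^kgu^{-k})=u^k\delta(g)$ involves negative powers of $\tau$ for a suitable $k\in\mathbb Z$. So $[\chi]\notin\Sigma^1(A_\Gamma)$. ∎

The following representation is in the style of the $W$-graphs of [KL].

**Lemma 3.2.** *If every edge between $U$ and $V$ has even label at least $6$, then $\rho$ and $x$ as in Lemma 3.1 exist.*

*Proof.* For distinct vertices $s,t$, define $n_{st}$ to be the label of $st$ if this edge lies within a side, half the label if it joins the two sides, and $3$ if there is no edge. For distinct $s,t$ on the same side, put $\kappa_{st}=2\cos(\pi/n_{st})$. Put $\kappa_{ss}=2$.

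For $u\in U$ and $v\in V$, let $m=n_{uv}\ge3$ and $\lambda_j=4\cos^2(j\pi/m)$. Choose complex numbers $b=b_{uv}$ and $d=d_{uv}$ as follows:

- if $m=3$, take $(b,d)=(0,1)$;
- if $m=4$, take $(b,d)=(1,0)$;
- if $m\ge5$, require $d^2=\lambda_1\lambda_2$ and $1+b^2+d^2=\lambda_1+\lambda_2$.

Let $E$ have basis $x$, $z_u$ ($u\in U$), and $y_v,y'_v$ ($v\in V$). Put $E_u=\langle x,z_u\rangle$ and $E_v=\langle y_v,y_v'\rangle$. Define linear maps by
$$\begin{aligned}
C_u&:\ x\mapsto2x,&z_{u'}&\mapsto\kappa_{uu'}z_u,&y_v&\mapsto x+b_{uv}z_u,&y'_v&\mapsto d_{uv}z_u,\\
C_v&:\ x\mapsto y_v,&z_u&\mapsto b_{uv}y_v+d_{uv}y'_v,&y_{v'}&\mapsto\kappa_{vv'}y_v,&y'_{v'}&\mapsto\kappa_{vv'}y'_v.
\end{aligned}$$
Each $C_s$ maps $E$ into $E_s$ and equals $2$ on $E_s$. So $\rho(s)=1-C_s$ is an involution.

Fix $s\ne t$, and put $g=\rho(s)\rho(t)$ and $m=n_{st}$. We exhibit a subspace that contains the image of $C_s-C_t$ and is annihilated by $N_m(g)$.

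*Case $s,t\in U$.* The $x$-coordinates of $C_s$ and $C_t$ agree, so the image lies in $\langle z_s,z_t\rangle$. This plane is the standard reflection representation of the dihedral group of order $2m$. On it, $g$ is a rotation of order $m$, so $N_m(g)=0$.

*Case $s,t\in V$.* The image lies in $E_s\oplus E_t$, which is the sum of two such planes.

*Case $s=u\in U$, $t=v\in V$.* The image lies in $E_u\oplus E_v$. Suppose that $0\neq f\in E_u$ and $C_uC_vf=\lambda_jf$, where $0<j<m/2$. The plane $\langle f,C_vf\rangle$ is invariant under $\rho(u)$ and $\rho(v)$. On it, $g$ has determinant $1$ and trace $\lambda_j-2=2\cos(2\pi j/m)$. So its eigenvalues are distinct nontrivial $m$-th roots of unity, and $N_m(g)$ vanishes on this plane.

The matrix of $C_uC_v$ on $E_u$ is
$$\begin{pmatrix}1&b\\ b&b^2+d^2\end{pmatrix}.$$
For $m=3$ this is the identity, and $\lambda_1=1$. For $m\ge5$ it has the distinct eigenvalues $\lambda_1,\lambda_2$. In both cases $d\ne0$, so $C_v:E_u\to E_v$ is bijective, and $E_u\oplus E_v$ is the sum of two planes of the kind just described.

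For $m=4$, the vector $f=x+z_u$ has eigenvalue $\lambda_1=2$ and gives one such plane. On the complement $\langle x-z_u,y'_v\rangle$ we have $g=-1$, and $N_4(-1)=0$. So for every $m\geq3$, the operator $N_m(g)$ annihilates $E_u\oplus E_v$.

Since $g-1=(C_t-C_s)\rho(t)$, in all cases $g^m-1=N_m(g)(g-1)=0$. Two involutions whose product has order dividing $m$ satisfy the Artin relation of every length divisible by $m$. So $\rho$ is a representation of $A_\Gamma$.

Finally, $x\in E_u$. So in the third case $N_m(g)x=0$, and also $N_m(g^{-1})x=g^{1-m}N_m(g)x=0$. ∎

**Proof of Theorem C.** An edge joining a vertex with $\chi=0$ to one with $\chi\ne0$ has even label. So killing the vertices with $\chi=0$ defines a surjection onto the Artin group of the remaining induced subgraph, and $\chi$ factors through it. Membership in $\Sigma^1$ passes to quotients, by projecting paths in the Cayley graph. The first assertion now follows from Lemmas 3.1 and 3.2.

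If no label is 4 and $\mathrm{Liv}(\chi)$ is disconnected, take one component and the union of the others as the two sets. Together with (F2), this proves the second assertion. ∎

**Proof of Corollary D.** If $\Lambda$ contains $4$ and $2n$ with $n\ge3$ odd, use Theorem A with both arbitrary labels equal to 4. If $4\notin\Lambda$, use Theorem C. In the remaining case, all even labels greater than 2 are divisible by 4, and the conjecture is a result of [EM]. It also follows from the argument above, using Lemma 3.1 with $E=\mathbb C$, $\rho(u)=1$ and $\rho(v)=-1$. ∎

## 4. Undecidability

We encode subgroup membership in the existence of a proper fork.

### 4.1. Three ways to extend a fork

Call a fork *good* if every $X_k$ is countably infinite and $\xi_k\ne\eta_k$ for all $k\ge0$. When we enlarge the graph, an *extension* of a fork $X$ is a fork on a set containing $X$, with the same points $\xi_k,\eta_k$, in which the old generators act on $X$ as before.

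Fix reference vertices $u_*\in U$ and $v_*\in V$. In any fork, put
$$a=\alpha(u_*),\qquad z=\alpha(v_*).$$
Call $u\in U$ *regular* if $\alpha(u)=a$, and call $v\in V$ *regular* if $\alpha(v)=z$. For regular vertices define points of $X_0$ by
$$\beta(u)=u^{-1}z,\qquad\beta(v)=va.$$
If $u$ and $v$ are regular, then $vu$ sends $\xi_0\mapsto\eta_0\mapsto\beta(v)$ and $\beta(u)\mapsto\xi_0$. Hence
$$(vu)^3\xi_0=\xi_0\iff\beta(u)=\beta(v),\tag{2}$$
$$(vu)^4\xi_0=\xi_0\iff u\beta(v)=v^{-1}\beta(u).\tag{3}$$

For $m=2,3$, an *$m$-wire* between distinct vertices $s,s'$ is a path whose interior vertices are new, whose vertices alternate between the sides, and whose edges all have label $2m$. Its length is 10 if $s,s'$ lie on the same side, and 11 otherwise.

By Lemma 2.2 and (1), a 2-wire forces $\alpha(s)=\alpha(s')$. By (2), a 3-wire with regular vertices forces $\beta(s)=\beta(s')$. The next lemma says that wires force nothing more.

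**Lemma 4.1.** *Let $X$ be a good fork.*

*(a) If $\alpha(s)=\alpha(s')$, the fork extends over a 2-wire from $s$ to $s'$, on the same set $X$.*

*(b) If $a\ne z$, and $s,s'$ are regular with $\beta(s)=\beta(s')$, the fork extends over a 3-wire from $s$ to $s'$, on the same set $X$, with all the new vertices regular.*

*Proof.* First we show that, for $m=2,3$, every permutation of a countably infinite set is a product of eight permutations $\gamma$ with $\gamma^m=1$. Each cycle, finite or infinite, is a product of two reflections. So two factors suffice for $m=2$. An involution with finitely many transpositions is a product of two involutions with infinitely many. An involution with infinitely many transpositions is a product of two permutations of order 3: pair off its transpositions and use $(1\,2)(3\,4)=(1\,2\,3)(2\,3\,4)$. This settles $m=3$.

Call a sequence of bijections $f_0,\dots,f_r$ an *$m$-chain* if $(f_i^{-1}f_{i+1})^m=1$ for all $i$. We have shown that any two bijections between two given countably infinite sets are joined by an $m$-chain of any length $r\ge8$.

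Let the wire be $s=s_0,\dots,s_r=s'$. For each $k$ we construct an $m$-chain of bijections $f_i:X_k\to X_{k-1}$ from $\bar s$ to $\bar s'$, and let $\bar s_i$ act as $f_i$. Then $(vu)^m=(uv)^m=1$ on every edge of the wire, so the Artin relations hold. We must also meet the fork conditions.

*Let $k\ne0$.* We first choose $f_1$ so that it sends both $\xi_k\mapsto\xi_{k-1}$ and $\eta_k\mapsto\eta_{k-1}$. For $k<0$, take $f_1=f_0$. For $k>0$, suppose that $s\in U$; the other case is symmetric. The points $\eta_k$ and $f_0^{-1}\eta_{k-1}$ both differ from $\xi_k$. Take $f_1=f_0\gamma$, where $\gamma$ is the identity or an $m$-cycle, fixes $\xi_k$, and sends $\eta_k$ to $f_0^{-1}\eta_{k-1}$.

Choose $f_{r-1}$ in the same way from $f_r$. Since $r-2\ge8$, we can join $f_1$ to $f_{r-1}$ by an $m$-chain whose values on $\xi_k$ and $\eta_k$ do not change.

*Let $k=0$.* Prescribe $f_i$ on $m$ points as follows.

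| | points | images if $s_i\in U$ | images if $s_i\in V$ |
|---|---|---|---|
| $m=2$ | $\xi_0,\ \eta_0$ | $\xi_{-1},\ \alpha(s)$ | $\alpha(s),\ \xi_{-1}$ |
| $m=3$ | $\xi_0,\ \eta_0,\ \beta(s)$ | $\xi_{-1},\ a,\ z$ | $z,\ \xi_{-1},\ a$ |

By hypothesis, $f_0$ and $f_r$ obey these rules. In a proper fork, $\alpha$ never takes the value $\xi_{-1}$. So the $m$ listed images are distinct, and hence so are the $m$ listed points. The two prescriptions differ by an $m$-cycle. On the complements of these finite sets, choose any $m$-chain from $f_0$ to $f_r$. For $m=3$, the table makes every $s_i$ regular. ∎

**Lemma 4.2.** *Let $X$ be a good fork and let $u,u'\in U$. Let $\psi:Z\to Z'$ be a bijection between $\langle u,u'\rangle$-invariant subsets of $X$. Suppose that $\psi$ commutes with $u$ and $u'$, lowers height by one, and sends $\xi_k$ to $\xi_{k-1}$ for all $k$. Add a vertex $t\in U$, joined to $u$ and $u'$ by edges labelled $2$. Then $X$ has a good extension in which $t|_Z=\psi$.*

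*Proof.* Let the old generators act on the first coordinate of $\widehat X=X\times\mathbb Z\times\mathbb N$. Give $X_k\times\{n\}\times\mathbb N$ height $k+n$, and identify $X$ with $X\times\{(0,0)\}$.

Classify the $\langle u,u'\rangle$-orbits up to equivariant height-preserving bijection. Every type that occurs in $\widehat X$ occurs countably infinitely often, as does each of its translates in height. This remains true after removing $Z$ or $Z'$. So there is an equivariant bijection $\widehat X\setminus Z\to\widehat X\setminus Z'$ lowering height by one. Together with $\psi$, it defines $t$. ∎

**Lemma 4.3.** *Let $C$ be a subgroup of two countable groups $G_1,G_2$, which have integer-valued characters agreeing on $C$. Let a countable graded set $X$ carry a graded $G_1$-action. Let it also carry a graded $C$-action, possibly different from the restriction of the first. Suppose that this $C$-action extends to a graded $G_2$-action on a $C$-invariant subset $Z$.*

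*Then there is a countable graded set $X^+\supseteq X$ with graded actions of $G_1$ and $G_2$ such that:*

- *the $G_1$-action extends the given one;*
- *the $G_2$-action extends the given actions of $C$ on $X$ and of $G_2$ on $Z$;*
- *the two actions of $C$ agree on $X^+\setminus X$.*

*Proof.* Start with the $C$-set $T_0=X\setminus Z$. Embed $T_n$ in the induced graded set $G_2\times_CT_n$ for even $n$, and in $G_1\times_CT_n$ for odd $n$. Let $T_{n+1}$ be the complement of $T_n$; it is again a $C$-set. Put $X^+=X\sqcup T_1\sqcup T_2\sqcup\cdots$. Then $G_1$ acts on each of $X$, $T_1\sqcup T_2$, $T_3\sqcup T_4,\dots$, and $G_2$ acts on each of $Z$, $T_0\sqcup T_1$, $T_2\sqcup T_3,\dots$. ∎

### 4.2. The graph associated with a word

Let $P=\langle g_1,g_2\rangle\times\langle g_3,g_4\rangle\cong F_2\times F_2$. By (F4), fix a finitely generated subgroup $K\le P$ with undecidable membership problem. We may assume that all elements of $K$ have even word length. Indeed, if $K$ contains an element $\kappa$ of odd length, then a word $\omega$ of odd length lies in $K$ exactly when $\kappa\omega$ lies in the even subgroup of $K$, and we replace $K$ by that subgroup. With this assumption, no $g_i$ fixes a point of $P/K$.

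Given a nonempty word $\omega$ in the $g_i^{\pm1}$, form a finite directed graph as follows. At a vertex $0$, attach loops spelling a fixed finite set of generators of $K$. Also attach a path spelling $\omega$, from $0$ to a new vertex $1$. Words are read from right to left, and inverse letters traverse edges backwards.

Let $J$ be the vertex set of this directed graph. Record each edge from $j$ to $j'$ labelled $g_i$ as a *constraint* $(j,i,j')$. A *solution* in a $P$-set is a family of points $(y_j)_{j\in J}$ with $g_iy_j=y_{j'}$ for every constraint. In any solution, $K$ fixes $y_0$ and $y_1=\omega y_0$. There is also a solution in $P/K$ with $y_0=K$. Therefore:

- if $\omega\in K$, every solution has $y_0=y_1$;
- if $\omega\notin K$, there is a solution in $P/K$ with $y_0\ne y_1$.

We now define a two-sided labelled graph, the *core*.

- The side $V$ consists of $v_*$, vertices $b_i,c_i$ for $1\le i\le4$, and vertices $n_j$ for $j\in J$.
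- The side $U$ consists of $u_*$, a vertex $q$, and six vertices $u,u',p,t,w,w'$ for each constraint. We omit the constraint from their notation.
- Edges labelled 2 join each of $b_1,c_1,b_2,c_2$ to each of $b_3,c_3,b_4,c_4$.
- For each constraint $(j,i,j')$, edges labelled 2 form the hexagon $u,t,u',w',p,w$, in this cyclic order. Edges labelled 8 join $u$ to $b_i$ and $u'$ to $c_i$.
- An edge labelled 8 joins $q$ to $n_1$.

Obtain $\Gamma(\omega)$ from the core by adding wires in two rounds.

1. Add 3-wires from $v_*$ to each $b_i$ and each $c_i$, and from $q$ to $n_0$. For each constraint $(j,i,j')$, add 3-wires from $t$ to $v_*$, from $u$ to $n_j$, and from $u'$ to $n_{j'}$.
2. Add one 2-wire from each vertex present after round 1, other than $u_*$ and $v_*$. It ends at $v_*$ if the vertex lies in $V$ or is one of the vertices $w,w'$. Otherwise it ends at $u_*$.

The graph $\Gamma(\omega)$ is computable from $\omega$ and has labels in $\{2,4,6,8\}$.

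It is also triangle-free. Each side of the core is bipartite. In the core, a vertex of $U$ has at most one neighbour in $V$, and the $U$-neighbours of a vertex of $V$ are pairwise nonadjacent. Wires create no triangles.

**Proposition 4.4.** *If $\omega\in K$, then $\Gamma(\omega)$ has no proper fork.*

*Proof.* Take any fork. The 2-wires give $w\eta_0=w'\eta_0=z$. They also make all other vertices of the core and of the 3-wires regular. Put $y=\beta(v_*)$ and $y_j=\beta(n_j)$. For a constraint $(j,i,j')$, the 3-wires give
$$\beta(b_i)=\beta(c_i)=\beta(t)=y,\qquad\beta(u)=y_j,\qquad\beta(u')=y_{j'}.$$

We have $u\eta_0=p\eta_0=u'\eta_0=a$. Applying $w$, which commutes with $u$ and $p$, gives $uz=pz$. Applying $w'$, which commutes with $p$ and $u'$, gives $pz=u'z$. So $uz=u'z$. Since $t$ commutes with $u$ and $u'$, and $t^{-1}z=y$, we get $uy=u'y$.

By Lemma 2.2 and (3), the two edges labelled 8 now give
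$$b_i^{-1}y_j=uy=u'y=c_i^{-1}y_{j'}.$$
The assignment $g_i\mapsto c_ib_i^{-1}$ defines an action of $P$ on $X_0$, and we have shown that $(y_j)$ is a solution. Hence $y_0=y_1$.

It follows that $\beta(q)=y_0=\beta(n_1)$. By (2), $(n_1q)^3$ fixes $\xi_0$. By Lemma 2.2, so does $(n_1q)^4$. Therefore $\eta_0=n_1q\xi_0=\xi_0$. ∎

**Proposition 4.5.** *If $\omega\notin K$, then $\Gamma(\omega)$ has a good fork.*

*Proof.* Take a solution in $Y=P/K$ with $y_0\ne y_1$. Note that $y_j\ne y_{j'}$ for every constraint $(j,i,j')$.

**Step 1: the side $V$ of the core, and the vertices $u_*$ and $q$.** Let
$$D=Y\sqcup\{O,O',O''\}\sqcup D_\infty,\qquad X_k=D\times\{k\},$$
where $D_\infty$ is countably infinite. Let $P$ act trivially on $D\setminus Y$, and identify $y_j$ with $(y_j,0)$. Put
$$\eta_k=(O,k),\qquad \xi_k=\begin{cases}(O,k)&k<0,\\(O',k)&k\ge0,\end{cases}$$
$$z=(O',-1),\qquad a=(O'',-1),\qquad y=(O'',0).$$
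Let $\sigma(d,k)=(d,k+1)$. Using cycle notation for permutations, define
$$v_*=b_i=\sigma,\qquad c_i(d,k)=(g_id,k+1),\qquad n_j=(y\ \,y_j)\,\sigma,$$
$$u_*=\sigma^{-1}(\xi_0\ \,\eta_0\ \,y),\qquad q=n_1^{-1}(\xi_0\ \,\eta_0\ \,y_1\ \,y_0).$$
These permutations satisfy the fork conditions, the commutation relations in $V$, and $(n_1q)^4=1$. We have $\alpha(u_*)=a$ and $\alpha(v_*)=z$, and all these vertices are regular. Moreover
$$\beta(v_*)=\beta(b_i)=\beta(c_i)=y,\qquad\beta(n_j)=y_j,\qquad\beta(q)=y_0.$$

**Step 2: the vertices $u,u',p$.** We treat each constraint $(j,i,j')$ independently. Choose nine distinct elements $d_{r,\nu}\in D_\infty$, indexed by $r\in\mathbb Z/3$ and $\nu\in\{1,2,3\}$. Define $[r,k]_\nu=(d_{r,\nu},k)$, with seven exceptions:
$$\begin{aligned}
&[0,0]_1=\eta_0,&&[0,-1]_1=a,\\
&[0,0]_2=y_j,&&[0,-1]_2=z,&&[1,0]_2=y_{j'},\\
&[0,0]_3=y,&&[0,-1]_3=\sigma^{-1}y_j.
\end{aligned}$$
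The points $[r,k]_\nu$ and $\xi_k$ are pairwise distinct. Let $Z_\nu=\{[r,k]_\nu\}_{r,k}$, let $Z_0=\{\xi_k\}_k$, and let $Z=Z_0\cup Z_1\cup Z_2\cup Z_3$.

Define permutations $u,u',p$ of $Z$. Each acts by $\xi_k\mapsto\xi_{k-1}$ and $[r,k]_\nu\mapsto[r,k-1]_\nu$, except that
$$\begin{aligned}
p[r,1]_1&=[r+1,0]_1,&p[r,0]_2&=[r+1,-1]_2,\\
u'[r,1]_3&=[r-1,0]_3,&u'[r,0]_2&=[r-1,-1]_2.
\end{aligned}\tag{4}$$
All three send $\eta_0$ to $a$, and $uy_j=z=u'y_{j'}$. So they will be regular, with $\beta(u)=y_j$ and $\beta(u')=y_{j'}$. Extend $p$ to any permutation of $X$ that lowers height by one.

To extend $u$ and $u'$, consider the injections $\gamma=b_iu$ and $\gamma'=c_iu'$ from $Z$ to $X$. They preserve height and move only finitely many points. They contain the 4-cycles
$$(\xi_0\ \,\eta_0\ \,y\ \,y_j)\qquad\text{and}\qquad(\xi_0\ \,\eta_0\ \,y\ \,y_{j'}),$$
respectively. The second uses $g_iy_j=y_{j'}$.

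The other points moved by $\gamma$ are
$$[0,1]_1,\quad[0,1]_2,\quad[1,1]_2,\quad a,\quad z,\quad\sigma^{-1}y_j,\quad[0,1]_3,\quad y_{j'},$$
and $\gamma$ sends each of them out of $Z$. The map $\gamma'$ also sends the first six out of $Z$. Its remaining moved points form the two paths
$$[0,1]_3\mapsto[2,1]_3\mapsto[1,1]_3\mapsto(O'',1),\qquad y_j\mapsto[2,0]_2\mapsto(d_{1,2},0),$$
which end outside $Z$.

Thus each of $\gamma,\gamma'$ consists of fixed points, one 4-cycle, and finitely many disjoint paths with at most four points each. Close each path to a 4-cycle, adding unused points of the same height where needed. Fix all remaining points of $X$. This extends $\gamma$ and $\gamma'$ to height-preserving permutations with $\gamma^4=\gamma'^4=1$.

Set $u=b_i^{-1}\gamma$ and $u'=c_i^{-1}\gamma'$. These extend the given permutations of $Z$, and both relations with label 8 hold.

**Step 3: the vertices $t,w,w'$.** Define three partial bijections that lower height by one. Each acts on $Z_0$ by $\xi_k\mapsto\xi_{k-1}$. In addition:

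- $t$ agrees with $u$ on $Z_1$, and $t[r,k]_3=[r,k-1]_2$;
- $w[r,k]_1=[r,k-1]_2$;
- $w'[r,k]_1=[-r,k-1]_2$ for $k\le0$, and $w'[r,k]_1=[1-r,k-1]_2$ for $k\ge1$.

By (4), and since $u=u'$ on $Z_1$, the map $t$ commutes with $u$ and $u'$. By (4), $w$ commutes with $u$ and $p$. Also $w'$ commutes with $u'$ and $p$. This is immediate except at the points $[r,1]_1$, where
$$w'u'[r,1]_1=[-r,-1]_2=u'w'[r,1]_1,$$
$$w'p[r,1]_1=[-r-1,-1]_2=[2-r,-1]_2=pw'[r,1]_1.$$
Apply Lemma 4.2 to these maps one after another, for all constraints. We obtain a good fork for the core. In it,
$$t\eta_0=a,\qquad ty=z,\qquad w\eta_0=w'\eta_0=z.$$

**Step 4: the wires.** We have $a\neq z$. The two ends of each 3-wire are regular and have the same value of $\beta$. So Lemma 4.1(b) extends the fork over all the 3-wires, with regular interior vertices. The two ends of each 2-wire then have the same value of $\alpha$, and Lemma 4.1(a) completes the construction. ∎

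### 4.3. Connecting the sides

Let $\ell\in\{2,3\}$. Obtain $\Gamma_\ell(\omega)$ from $\Gamma(\omega)$ as follows. Add a vertex $e$ to $V$. Join it to each old vertex of $V$ by a path of length two, with both labels $\ell$ and with a new middle vertex in $V$. Then add a vertex $f$ to $U$, and join it to each old vertex of $U$ in the same way. The result is triangle-free, and both sides are connected.

In a fork, let $\varphi$ be the involution that exchanges $\xi_k$ and $\eta_k$ for every $k$ and fixes all other points.

**Lemma 4.6.** *If $\omega\notin K$, then $\Gamma_\ell(\omega)$ has a good fork in which $f$ acts as $\varphi e^{-1}\varphi$.*

*Proof.* Start with the fork of Proposition 4.5. Apply Lemma 4.3 with $G_1=A_{\Gamma(\omega)}$, with $G_2$ the Artin group of the enlarged side $V$, and with $C$ the Artin group of the old side $V$. By (F3), $C$ embeds in both. Use the restricted $C$-action, and take $Z=\{\eta_k\}_k$, on which every generator of $G_2$ acts by $\eta_k\mapsto\eta_{k+1}$. This adds $e$ and its paths.

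Now let $G_1$ be the Artin group of the graph built so far, and let $G_2$ be that of the enlarged side $U$. Write $A_U$ for the Artin group of the old side $U$. By (F3), $C=A_U*\langle f\rangle$ embeds in $G_2$. Since $e$ has no neighbour in $U$, it also embeds in $G_1$ by $f\mapsto e^{-1}$. The characters agree on $C$.

Let $C$ act with $A_U$ acting as before and $f$ acting as $\varphi e^{-1}\varphi$. Every generator of $C$ sends $\xi_k$ to $\xi_{k-1}$. So on $Z=\{\xi_k\}_k$ the action extends to $G_2$, with every generator acting in this way.

Apply Lemma 4.3 again. The two resulting actions of $A_U$ agree on both old and new points, so we obtain a good fork for $\Gamma_\ell(\omega)$. On the new points, $f=e^{-1}$ and $\varphi=1$. Hence $f=\varphi e^{-1}\varphi$ everywhere. ∎

**Proof of Theorem B(a).** A fork for $\Gamma_2(\omega)$ restricts to one for $\Gamma(\omega)$. By Proposition 4.4 and Lemma 4.6, $\Gamma_2(\omega)$ therefore has a proper fork exactly when $\omega\notin K$. By Lemma 2.1, $\ker\chi$ is finitely generated exactly when $\omega\in K$. This is undecidable. ∎

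**Proof of Theorem B(b).** Build a two-sided graph $\Delta(\omega)$ from $\Gamma_3(\omega)$. For each vertex $s$, add a vertex $\tilde s$ on the opposite side. Add the following edges:

- $s\tilde s$, with label 12, for every $s$;
- $\tilde s\tilde s'$, with label 3, whenever $ss'$ has label 3;
- $e\tilde f$ and $f\tilde e$, with label 3.

The old vertices span a triangle-free graph, and so do the new ones. A triangle meeting both sets would have a vertex with two adjacent neighbours in the other set. The only possible pairs are $\{e,f\}$ and $\{\tilde e,\tilde f\}$, and neither is an edge. So $\Delta(\omega)$ is triangle-free. Each side is connected by edges labelled 3, and every vertex has a neighbour on the opposite side. Put $G=A_{\Delta(\omega)}$.

*Suppose that $\omega\notin K$.* In the fork of Lemma 4.6, let $\tilde s$ act as $\varphi s^{-1}\varphi$. This satisfies the fork condition for the side of $\tilde s$, and the relations on the edges $\tilde s\tilde s'$. As permutations, $\tilde f=e$ and $\tilde e=f$, so the relations on $e\tilde f$ and $f\tilde e$ hold.

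On each $X_k$, the permutation $\tilde ss=\varphi\cdot(s^{-1}\varphi s)$ is a product of at most two transpositions. Hence $(\tilde ss)^6=1$, which gives the relation with label 12.

So $\Delta(\omega)$ has a proper fork, and $\ker\chi$ is not finitely generated. Since $\ker\chi/[G,G]$ is finitely generated, $[G,G]$ is not.

*Suppose that $\omega\in K$.* By Proposition 4.4 and Lemma 2.1, $\ker\chi$ is finitely generated. So $[\pm\chi]\in\Sigma^1(G)$.

Let $\psi$ be a character that is not a real multiple of $\chi$. It is constant on each side, because each side is connected by edges with odd label. If $\psi$ vanishes on one side, then $\mathrm{Liv}(\psi)$ is the subgraph spanned by the other side, which is connected and dominant. Otherwise $\mathrm{Liv}(\psi)$ is the whole connected graph $\Delta(\omega)$. By (F2), $[\psi]\in\Sigma^1(G)$ in both cases. By (F1), $[G,G]$ is finitely generated.

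Thus $[G,G]$ is finitely generated exactly when $\omega\in K$, which is undecidable. ∎
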